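\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}\newcommand{\TT}{\mathbf T}
\newcommand{\JJ}{\mathbb J}\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ka}{\mathsf a}\newcommand{\kb}{\mathsf b}\newcommand{\kc}{\mathsf c}
\newcommand{\uphi}{\underline\varphi}\newcommand{\ux}{\underline x}
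\newcommand{\bM}{\overline M}\newcommand{\bQ}{\overline Q}
\newcommand{\eps}{\varepsilon}\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}

\title[Stability of lattice wave trains]{Nonlinear asymptotic stability and scattering near wave trains of Hamiltonian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study square-summable perturbations of periodic traveling waves of arbitrary amplitude in Hamiltonian networks of weakly coupled anharmonic oscillators on $\Z^d$, $d\geq3$. Stability is governed by $d$ explicit numbers. When all of them are positive, we prove stability for all time in a space-modulated norm, uniform convergence back to the wave, and scattering. When one of them is negative, the wave is nonlinearly unstable. We assume neither integrability nor a gauge symmetry, and we allow quadratic nonlinearities. The results cover Klein--Gordon lattices, large waves of the $\phi^4$ lattice and fast sliding states of the Frenkel--Kontorova model.
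\end{abstract}

\maketitle

\section{Introduction}

When a stable periodic wave of a dissipative system is disturbed locally, it recovers by diffusion, and this process is well understood \cite{JNRZ}. A Hamiltonian system can only rely on dispersion. We prove here that dispersion does restore the wave, at the nonlinear level, in a large class of non-integrable lattices.

\subsection{Preliminary observations}

Our waves fill the whole space, whereas their perturbations are square-summable. In this setting, the nonlinear theorems that we know of for Hamiltonian systems rest on one of three special structures. A gauge symmetry turns plane waves into constant states, which leads to orbital stability \cite{Zhi} and, for the Gross--Pitaevskii equation, to scattering \cite{GNT}. Inverse scattering gives large-time asymptotics on periodic backgrounds for the Toda lattice and the Korteweg--de Vries equation \cite{KT,MT}. Finally, Bukieda and de Rijk \cite{BdR} have recently designed a method for steady waves on the line that are critical points of a conserved functional with nonnegative second variation. With it they proved that cnoidal waves are Lyapunov stable up to a modulation of the phase. Their theorem gives no decay. Dispersive decay near cnoidal waves was obtained by Rodrigues \cite{Rod} for the linearized equation, at a rate too slow to control nonlinear terms.

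A wave train of a general lattice has none of these structures. It is steady in no frame, and it is not a critical point of the energy, which is the only conserved quantity at hand. The available theory is mostly spectral: see \cite{KP} for small amplitudes, \cite{AMS,ACSA} for finitely many excited oscillators at weak coupling, and \cite{KR} for the link with Whitham's equations. On the nonlinear side, the closest result is Bambusi's proof \cite{Bam} of the asymptotic stability of the breathers of MacKay and Aubry \cite{MA}. Breathers are localized, so their perturbations radiate into a lattice at rest, and in \cite{Bam} the anharmonic part of the potential vanishes to order eight. Here every site oscillates. The coefficients of the linearized equation oscillate forever throughout the lattice, and the nonlinear terms are quadratic.

\subsection{Bounded stability}

Throughout, $d\geq3$. The oscillator at $n\in\Z^d$ is described by angle--action variables $x_n=(\theta_n,I_n)$, with $\theta_n\in\R$ and $I_n$ in an open interval. We consider
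\begin{equation}\label{e:lattice}
\dot x_n=\JJ\,\nabla_{x_n}H,\qquad
H=\sum_n\Big(h(I_n)+\eps\sum_{j=1}^dW_j(x_n,x_{n+\ee_j})\Big),\qquad
\JJ=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{equation}
where $(\ee_j)$ is the canonical basis and the sum defining $H$ is formal. The functions $h$ and $W_j$ are smooth, and $W_j$ is unchanged when $2\pi$ is added to both of its angles.

Fix a wave vector $\kappa\in\R^d$ and an action $I_*$ such that
\[
\omega:=h'(I_*)\neq0,\qquad h''(I_*)\neq0 .
\]
For small $\eps>0$, Lemma~\ref{l:profile} provides a wave train
\[
\ux_n(t)=X(\uphi_n(t)),\qquad \uphi_n(t)=\omega t+\kappa\cdot n,
\]
with $X(\varphi+2\pi)=X(\varphi)+(2\pi,0)$ and $X(\varphi)=(\varphi,I_*)+O(\eps)$. Its \emph{stability indices} are
\begin{equation}\label{e:indices}
a_j=h''(I_*)\,\overline W_j''(\kappa_j),\qquad
\overline W_j(y)=\frac1{2\pi}\int_0^{2\pi}W_j\big((\theta,I_*),(\theta+y,I_*)\big)\,d\theta .
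\end{equation}
Formal averaging predicts that slow phase disturbances obey $\partial_t^2\psi=\eps\sum_ja_j\partial_j^2\psi$. Positivity of the indices is therefore the familiar condition of modulational stability.

Since the frequency depends on the action, a small change of the actions makes the phases drift. We therefore use space-modulated stability in the sense of \cite{JNRZ}, which measures the phase only through its gradient. Set $\mu=\sqrt\eps$. Any configuration can be written uniquely as
\begin{equation}\label{e:coordinates}
x_n=X(\varphi_n)+(0,\mu r_n),\qquad \varphi_n=\uphi_n(t)+\psi_n .
\end{equation}
With $\nabla_j\psi_n=\psi_{n+\ee_j}-\psi_n$, we put $w=(\nabla\psi,r)$ and
\[
\cX=\{(\psi,r):\ w\in\ell^2,\ \psi_n\to0\text{ as }|n|\to\infty\},\qquad
\|(\psi,r)\|_\cX=\|w\|_{\ell^2}.
\]
By the Sobolev inequality $\|\psi\|_{\ell^{2d/(d-2)}}\leq C\|\nabla\psi\|_{\ell^2}$, this is a Banach space embedded in $\ell^\infty$. Every perturbation $x-\ux$ that is small in $\ell^2$ is small in $\cX$.

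\begin{theorem}[\emph{Bounded stability}]\label{t:bounded}
Assume that $a_j>0$ for all $j$. There is $\eps_0>0$ such that for each $\eps\in(0,\eps_0)$ there are $\delta,C>0$ with the following property. If $\|(\psi,r)(0)\|_\cX\leq\delta$, the solution of \eqref{e:lattice} is global and
\[
\sup_{t\in\R}\|(\psi,r)(t)\|_\cX\leq C\,\|(\psi,r)(0)\|_\cX .
\]
\end{theorem}

Except for vanishing indices, the sign condition is also necessary.

\begin{theorem}[\emph{Instability}]\label{t:unstable}
Assume that $a_j<0$ for some $j$. For each sufficiently small $\eps>0$ there is $c>0$ such that some solutions starting arbitrarily close to $0$ in $\cX$ reach $\|(\psi,r)(t)\|_\cX\geq c$ at a positive time.
\end{theorem}

\subsection{Asymptotic stability}

We have no Lyapunov functional behind Theorem~\ref{t:bounded}. The perturbation stays small because it disperses, and the theorem is proved together with the following one.

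\begin{theorem}[\emph{Asymptotic stability}]\label{t:asymptotic}
If $2<q<\infty$ and $1/q+1/p=1/2$, the solutions of Theorem~\ref{t:bounded} satisfy $\|w\|_{L^q(\R;\ell^p)}\leq C_q\|w(0)\|_{\ell^2}$. Moreover
\[
\lim_{t\to\pm\infty}\ \sup_{n\in\Z^d}|x_n(t)-\ux_n(t)|=0 .
\]
\end{theorem}

No weight is imposed on the data, and no phase shift survives in the limit.

\subsection{Large-time behavior}

In the norm of $\cX$, the perturbation eventually follows the linear dynamics.

\begin{theorem}[\emph{Scattering}]\label{t:scattering}
For each solution of Theorem~\ref{t:bounded} there are solutions $(\psi^\pm,r^\pm)\in C(\R;\cX)$ of the equations linearized at the wave such that
\[
\lim_{t\to\pm\infty}\|(\psi,r)(t)-(\psi^\pm,r^\pm)(t)\|_\cX=0 .
\]
\end{theorem}

The linear dynamics is itself conjugate to a system with constant coefficients, whose frequencies at wave vector $k$ are $\pm2\big(\eps\sum_ja_j\sin^2(k_j/2)\big)^{1/2}+O(\eps)$. See Proposition~\ref{p:spectrum}.

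\subsection{Three classical lattices}

Call a wave \emph{stable} if the conclusions of Theorems~\ref{t:bounded}, \ref{t:asymptotic} and~\ref{t:scattering} hold, and \emph{unstable} if that of Theorem~\ref{t:unstable} does. Let $\Delta$ be the discrete Laplacian and $V$ a smooth potential. Only the first of the following models contains a small parameter.

\begin{corollary}\label{c:examples}\leavevmode
\begin{enumerate}
\item \emph{Klein--Gordon lattices}, $\ddot q_n+V'(q_n)=\eps\Delta q_n$. Let $q_*(\omega t)$ be a nonconstant solution of $\ddot q+V'(q)=0$ with least period $2\pi/\omega$. Assume that the derivative $\omega_E$ of the frequency with respect to the energy is nonzero on this orbit. For small $\eps>0$, the corresponding wave train with wave vector $\kappa$ is stable if all the numbers
\[
\omega_E\int_0^{2\pi}q_*'(\theta)\,q_*'(\theta+\kappa_j)\,d\theta
\]
are positive, and unstable if one is negative. In particular the synchronous oscillation, $\kappa=0$, is stable if $\omega_E>0$ and unstable if $\omega_E<0$.
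\item \emph{The $\phi^4$ lattice}, $\ddot q_n-\Delta q_n+mq_n+q_n^3=0$, with $m\in\R$. For each $\kappa$ there is a family of wave trains with wave vector $\kappa$ and amplitude tending to infinity. At large amplitude they are stable if $\cos\kappa_j>0$ for all $j$, and unstable if $\cos\kappa_j<0$ for some $j$.
\item \emph{The Frenkel--Kontorova model}, $\ddot q_n-\Delta q_n+V'(q_n)=0$, with $V$ of period $2\pi$. For each $\kappa$ and each sufficiently large speed $v$ there is a stable sliding state $q_n=\Theta(vt+\kappa\cdot n)$, where $\Theta-\Id$ is $2\pi$-periodic.
\end{enumerate}
\end{corollary}

\subsection{Perspectives}

The threshold $\eps_0$ depends on $I_*$ and $\kappa$, and $\delta$ depends on $\eps$. We do not treat the borderline case $\min_ja_j=0$. Some restriction on the coupling is to be expected, since the oscillation may otherwise excite phonons by parametric resonance; see \cite{SE} for sliding states. Some restriction on the dimension is necessary for decay: when $d=1$, the class \eqref{e:lattice} contains Fermi--Pasta--Ulam--Tsingou chains, which carry solitary waves of arbitrarily small energy \cite{FP}. The case $d=2$ remains open.

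\subsection{Structure of the paper}

In Section~\ref{s:preparation} we write the dynamics as exact conservation laws for the phase gradient and a corrected energy density. A normal form that preserves this structure then removes the oscillations from the linear and quadratic terms. Its coefficients are evaluated at the true phase $\varphi$, so that only $\nabla\psi$ appears in the remainders. In Section~\ref{s:stability} we prove Theorems~\ref{t:bounded} and~\ref{t:unstable}. The remaining quadratic terms are controlled there by combining the conservation form with the absence of three-wave resonances. Section~\ref{s:behavior} proves Theorems~\ref{t:asymptotic} and~\ref{t:scattering}. Appendix~\ref{s:examples} proves the corollary, and Appendix~\ref{s:oscillatory} proves the estimates on the dispersion relation.

\section{Spectral preparation}\label{s:preparation}

Symbols such as $O(1)$ and $O(\mu)$ are uniform as $\eps\to0$. We write $\|\cdot\|_p$ for the norm of $\ell^p(\Z^d)$, $\langle\cdot\rangle$ for the mean of a $2\pi$-periodic function, and $\dv G_n=\sum_j(G_{j,n}-G_{j,n-\ee_j})$. The gradients of $W_j$ in its two arguments are $\nabla_1W_j$ and $\nabla_2W_j$.

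\subsection{Profiles}

\begin{lemma}\label{l:profile}
For small $\eps$ there is a smooth $X=(\Theta,\cI)$ such that $X(\omega t+\kappa\cdot n)$ solves \eqref{e:lattice}, and $X(\varphi)-(\varphi,I_*)$ is $2\pi$-periodic and $O(\eps)$ in every $C^s$.
\end{lemma}

\begin{proof}
Let $\mathcal W(\varphi)=\sum_j\big[\nabla_1W_j(X(\varphi),X(\varphi+\kappa_j))+\nabla_2W_j(X(\varphi-\kappa_j),X(\varphi))\big]$. We solve
\begin{equation}\label{e:profile}
\omega X'=\JJ\big(\nabla h(X)+\eps\mathcal W\big)+(0,\nu)
\end{equation}
for $\nu\in\R$ and $X=(\varphi+u,I_*+v)$, with $u,v$ periodic and $C^1$, and $\langle u\rangle=0$. At $\eps=0$ the derivative at the zero solution is $(u,v,\nu)\mapsto(\omega u'-h''(I_*)v,\ \omega v'-\nu)$. This is an isomorphism onto pairs of continuous periodic functions. The implicit function theorem gives a solution of size $O(\eps)$, and differentiating \eqref{e:profile} gives the bounds in $C^s$.

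The scalar product of \eqref{e:profile} with $\JJ X'$ reads $\nu\Theta'=X'\cdot(\nabla h(X)+\eps\mathcal W)$. The right-hand side has the same mean as the derivative of the periodic function $h(\cI)+\eps\sum_jW_j(X,X(\cdot+\kappa_j))$. Hence $\nu=0$.
\end{proof}

\subsection{Operators with modulated coefficients}

For $m\in\Z^d$ let $|m|=\sum_j|m_j|$. We have
\begin{equation}\label{e:shift}
\varphi_{n+m}=\varphi_n+\kappa\cdot m+(\psi_{n+m}-\psi_n).
\end{equation}
We fix a shortest lattice path from $0$ to each $m$, and regard the last difference as a signed sum of $|m|$ values of $\nabla\psi$.

For $j\in\{1,2\}$, a \emph{kernel of degree $j$} is a family $\ka=(\ka_{l,m})$, indexed by $l\in\Z$ and $m\in(\Z^d)^j$, of $j$-linear maps between finite-dimensional spaces, with $\ka_{-l,m}=\overline{\ka_{l,m}}$. It acts by
\[
\ka[\varphi](w^1,\dots,w^j)_n=\sum_{l,m}e^{il\varphi_n}\ka_{l,m}(w^1_{n+m_1},\dots,w^j_{n+m_j}).
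\]
Let $\cA_j^s$ be the Banach space of kernels with norm $\sum(1+|l|+|m|)^s|\ka_{l,m}|$. The norm in $\cA_j^0$ bounds the norm of $\ka[\varphi]:(\ell^{jp})^j\to\ell^p$. We put $\ka'=(il\ka_{l,m})$ and denote by $\langle\ka\rangle$ the part $l=0$ of $\ka$. If $\ka=\langle\ka\rangle$, we call $\ka$ \emph{constant} and omit $[\varphi]$.

The product $\circ$ of kernels is defined by composing the operators as if the last term of \eqref{e:shift} were absent. In degree one,
\[
(\ka\circ\kb)_{l,m}=\sum_{l_1+l_2=l,\ m_1+m_2=m}e^{il_2\kappa\cdot m_1}\,\ka_{l_1,m_1}\kb_{l_2,m_2}.
\]
This makes square kernels in $\cA_1^s$ a Banach algebra, and $\ka[\uphi]\,\kb[\uphi]=(\ka\circ\kb)[\uphi]$. For $\kc$ of degree two, the products $\ka\circ\kc$ and $\kc\circ(\ka,\kb)$ are defined likewise and are bounded for the same norms.

We write $\cO_j$ for any sequence whose $\ell^p$ norm is at most $C\|w\|_{jp}^j$ for all $p\in[1,\infty]$, as long as $\|w\|_\infty$ is small. Here $C$ and the smallness threshold may depend on $\eps$. By H\"older's inequality $\cO_i\cO_j=\cO_{i+j}$, also when the product is taken through a kernel of degree two, and every $\cO_{j+1}$ is an $\cO_j$. We write $f\approx g$ if $f-g=\kc[\varphi](w,w)+\cO_3$ for some fixed $\kc\in\cA_2^2$.

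\begin{lemma}\label{l:calculus}
Let $\ka,\kb\in\cA_1^3$ and $\kc\in\cA_2^2$. Then $\ka[\varphi]\,\kb[\varphi]w\approx(\ka\circ\kb)[\varphi]w$, and
\begin{align*}
\ka[\varphi]\,\kc[\varphi](w,w)&=(\ka\circ\kc)[\varphi](w,w)+\cO_3,\\
\kc[\varphi](\ka[\varphi]w,\kb[\varphi]w)&=(\kc\circ(\ka,\kb))[\varphi](w,w)+\cO_3 .
\end{align*}
\end{lemma}

\begin{proof}
With $\varsigma=\psi_{n+m_1}-\psi_n$, formula \eqref{e:shift} gives
\[
e^{il_2\varphi_{n+m_1}}=e^{il_2(\varphi_n+\kappa\cdot m_1)}\big(1+il_2\varsigma+O(l_2^2\varsigma^2)\big).
\]
Insert this in $\ka[\varphi]\kb[\varphi]w$. The first term gives $\ka\circ\kb$. The second gives a kernel of degree two at the cost of a factor $|l_2||m_1|$, so this kernel lies in $\cA^2_2$. The third has $\ell^p$ norm at most $C\sum|\ka_{l_1,m_1}||\kb_{l_2,m_2}|\,l_2^2|m_1|^2\,\|w\|_{3p}^3$. For the other two identities, stop the expansion one order earlier.
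\end{proof}

\subsection{Conservation form}

Call a sequence \emph{local} if its $n$th term is a fixed smooth function of $\varphi_n$ and finitely many $w_{n+m}$, of period $2\pi$ in $\varphi_n$. By Taylor's formula, a local sequence that vanishes at $w=0$ is $\approx\ka[\varphi]w$ for a kernel $\ka$ in every $\cA_1^s$. We call $\ka[\varphi]w$ its linear part.

From \eqref{e:coordinates},
\begin{equation}\label{e:psi-r}
\dot\psi_n=F_n:=\frac{\dot\theta_n}{\Theta'(\varphi_n)}-\omega,\qquad
\mu\dot r_n=\dot I_n-\cI'(\varphi_n)(\omega+F_n).
\end{equation}
The right-hand sides are local by \eqref{e:shift}, and they vanish at $w=0$ by Lemma~\ref{l:profile}. Since $\cX\subset\ell^\infty$, \eqref{e:psi-r} is a smooth differential equation near $0$ in $\cX$, with period $2\pi/|\omega|$ in time.

For $Y=(Y_0,\vec Y)$ with values in $\R\times\R^d$, set $\cD Y=(\nabla Y_0,\dv\vec Y)$.

\begin{lemma}\label{l:conservation}
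There are local sequences $\eta$ and $G$ such that $y=(\nabla\psi,\eta)$ satisfies $\dot y=\cD(F,G)$ along solutions, and
\[
y\approx T_0[\varphi]w,\qquad (F,G)\approx\mu M[\varphi]w,\qquad \dot w\approx\mu U[\varphi]w .
\]
In every $\cA_1^s$ we have $T_0=\Id+O(\mu)$, $M=O(1)$, $U=O(1)$ and $\langle M\rangle=M_0+O(\mu)$, where
\[
M_0(\nabla\psi,r)=\big(h''(I_*)\,r,\ (\overline W_j''(\kappa_j)\nabla_j\psi)_{j}\big).
\]
\end{lemma}

\begin{proof}
Set
\[
\cE_n=h(I_n)+\eps\sum_jW_j(x_n,x_{n+\ee_j}),\qquad g_{j,n}=\nabla_2W_j(x_n,x_{n+\ee_j})\cdot\dot x_{n+\ee_j}.
\]
Since $\nabla_{x_n}H\cdot\dot x_n=0$, we have $\dot\cE=\eps\dv g$. Let $\underline\cE(\varphi_n)$ and $\underline g_j(\varphi_n)$ be the values of these local sequences at $w=0$. Then $\omega\underline\cE'=\eps\sum_j(\underline g_j-\underline g_j(\cdot-\kappa_j))$. Choose periodic functions $\gamma_j$ with $\omega\gamma_j'=\underline g_j-\langle\underline g_j\rangle$. The function $\underline\cE-\eps\sum_j(\gamma_j-\gamma_j(\cdot-\kappa_j))$ is then a constant $\cE_*$. Define
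\[
\eta=\frac{\cE-\cE_*-\eps\dv\gamma(\varphi)}{\omega\mu},\qquad
G_j=\frac\mu\omega\Big(g_j-\langle\underline g_j\rangle-\gamma_j'(\varphi)(\omega+F)\Big).
\]
Both are local and vanish at $w=0$, and $\dot\eta=\dv G$.

It remains to compute linear parts. Up to local terms that are $O(\eps)$ with all their derivatives, $\dot\theta_n=h'(\cI(\varphi_n)+\mu r_n)$ and $\dot I_n=0$. Also $X'=(1,0)+O(\eps)$. Hence the linear parts of $F$, $\dot r$ and $\eta$ are respectively
\[
\mu h''(I_*)r+O(\mu^2)w,\qquad O(\mu)w,\qquad r+O(\mu)w .
\]
In $g_{j,n}$, the factor $\dot x_{n+\ee_j}$ equals $(\omega,0)+O(\eps)$ at $w=0$ and has linear part $O(\mu)w$. So the linear part of $G_j$ is
\[
\mu\,\partial_{\theta'}^2W_j\big((\varphi,I_*),(\varphi+\kappa_j,I_*)\big)\nabla_j\psi+O(\mu^2)w,
\]
where $\theta'$ denotes the second angle. The mean of the coefficient displayed here is $\mu\overline W_j''(\kappa_j)$.
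\end{proof}

\subsection{Reduction to constant coefficients}

The next step combines a Floquet reduction with a quadratic normal form of the type introduced in \cite{Sha}. We perform both on the fluxes, which keeps every term inside $\cD$.

\begin{proposition}\label{p:reduction}
Let $s\geq3$ and let $\eps$ be small. There are $A\in\cA_1^s$, $B\in\cA_2^2$ and constant kernels $\bM\in\cA_1^s$, $\bQ\in\cA_2^2$, with $A=O(\mu)$ and $\bM=M_0+O(\mu)$, such that the following holds. Set
\[
Y=A[\varphi]w+B[\varphi](w,w),\qquad \chi=\psi-Y_0,\qquad\zeta=\eta-\dv\vec Y,\qquad z=(\nabla\chi,\zeta).
\]
Then, along solutions,
\begin{equation}\label{e:reduced}
\dot z=\cD\big(\mu\bM z+\bQ(z,z)+R\big),\qquad R=\cO_3 .
\end{equation}
Moreover $z=T[\varphi]w+\cO_2$ with $T=\Id+O(\mu)$ in $\cA_1^s$. In particular, when $\|w\|_\infty$ is small,
\begin{equation}\label{e:equivalence}
\tfrac12\|w\|_p\leq\|z\|_p\leq2\|w\|_p,\qquad 1\leq p\leq\infty .
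\end{equation}
\end{proposition}

\begin{proof}
We have $z=y-\cD Y$, so $\dot z=\cD((F,G)-\dot Y)$. Put $T=T_0-\cD\circ A$. Since $\dot\varphi=\omega+F$,
\[
\dot Y=(\omega+F)\big(A'[\varphi]w+B'[\varphi](w,w)\big)+A[\varphi]\dot w+B[\varphi](\dot w,w)+B[\varphi](w,\dot w).
\]
By Lemmas~\ref{l:calculus} and~\ref{l:conservation},
\[
(F,G)-\dot Y-\mu\bM z-\bQ(z,z)=K_1[\varphi]w+K_2[\varphi](w,w)+\cO_3,
\]
where
\begin{align*}
K_1&=\mu M-\omega A'-\mu A\circ U-\mu\bM\circ T,\\
K_2&=\kc-\omega B'-\mu B\circ(U,\Id)-\mu B\circ(\Id,U)+\mu\bM\circ\cD\circ B-\bQ\circ(T,T).
\end{align*}
Here $\kc\in\cA_2^2$ collects the quadratic terms implicit in the two lemmas and the quadratic part of $F\,A'[\varphi]w$. It depends on $A$ and $\bM$ but not on $B$ or $\bQ$. We must make $K_1$ and $K_2$ vanish.

Let $\partial^{-1}$ be the operator that discards the part $l=0$ of a kernel and divides the other coefficients by $il$. It has norm one on each $\cA_j^s$. Look for $\bM=\langle\Xi\rangle$ and $A=\mu\omega^{-1}\partial^{-1}\Xi$. Then $K_1=0$ becomes
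\[
\Xi=M-A\circ U-\bM\circ(T_0-\Id-\cD\circ A).
\]
The right-hand side is $M$ plus a polynomial in $\Xi$ with coefficients $O(\mu)$. The contraction principle in $\cA_1^s$ gives a solution $\Xi=M+O(\mu)$, and thus the bounds on $A$, $\bM$ and $T$.

Next look for $\bQ=\langle\Xi_2\rangle$ and $B=\omega^{-1}\partial^{-1}\Xi_2$. Since $T=\Id+O(\mu)$, the equation $K_2=0$ is a linear equation $(\Id+O(\mu))\Xi_2=\kc$ in $\cA_2^2$, solved by a Neumann series. Finally, \eqref{e:equivalence} follows from $\|\cO_2\|_p\leq C\|w\|_\infty\|w\|_p$.
\end{proof}

The same computation applies to the linearized equations, with $\varphi$ replaced by $\uphi$ and all nonlinear terms dropped. It shows that the linearized map $\cT(t):(\psi,r)\mapsto(\chi,\zeta)$ sends their solutions in $\ell^\infty$ to solutions of
\begin{equation}\label{e:linear}
\dot\chi=\mu Y_0,\qquad\dot\zeta=\mu\dv\vec Y,\qquad\text{with }(Y_0,\vec Y)=\bM(\nabla\chi,\zeta).
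\end{equation}
The map $\cT(t)$ is periodic in time and has the form $\ka[\uphi(t)]$ with $\ka=\Id+O(\mu)$ in $\cA_1^s$. So it has an inverse of the same form. Since $\cT(t)-\Id$ is $O(\mu)$ from $\cX$ to $\ell^2$, the map $\cT(t)$ is also uniformly invertible on $\cX$. It therefore conjugates the two linear flows, both on $\ell^\infty$ and on $\cX$.

\subsection{The dispersion relation}

For $k\in\TT^d=(\R/2\pi\Z)^d$, represented in $[-\pi,\pi]^d$, let $|k|=\max_j|k_j|/\pi$. Fourier multipliers are defined by $f(D)e^{ik\cdot n}=f(k)e^{ik\cdot n}$. Set
\[
\xi(k)=(e^{ik_j}-1)_j,\qquad E_0(k)=\sum_ja_j|\xi_j(k)|^2 .
\]
The symbols of $\nabla$ and $\dv$ are $\xi$ and $-\bar\xi\,\cdot$, where the dot is bilinear. The symbol of $\bM$ has the form $(\vec z,\zeta)\mapsto(\mathbf p\cdot\vec z+\alpha\zeta,\ \mathbf b\vec z+\mathbf q\zeta)$. In $C^s(\TT^d)$,
\[
\alpha=h''(I_*)+O(\mu),\qquad\mathbf b=\operatorname{diag}(\overline W_j''(\kappa_j))+O(\mu),\qquad\mathbf p,\mathbf q=O(\mu).
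\]
Thus \eqref{e:linear} has symbol $\mu K$, where
\[
K=\begin{pmatrix}\mathbf p\cdot\xi&\alpha\\-\bar\xi\cdot\mathbf b\xi&-\bar\xi\cdot\mathbf q\end{pmatrix}.
\]
The eigenvalues of $K$ are $i(\beta\pm\sqrt E)$, with
\[
i\beta=\tfrac12(\mathbf p\cdot\xi-\bar\xi\cdot\mathbf q),\qquad
E=\alpha\,\bar\xi\cdot\mathbf b\xi-\tfrac14(\mathbf p\cdot\xi+\bar\xi\cdot\mathbf q)^2 .
\]
These formulas give
\begin{equation}\label{e:close}
\|\beta\|_{C^s}+\|E-E_0\|_{C^s}=O(\mu),\qquad\beta=O(\mu|k|),\qquad E-E_0=O(\mu|k|^2).
\end{equation}
Our change of variables is not symplectic, so we still have to show that these eigenvalues are imaginary.

\begin{proposition}\label{p:spectrum}
Assume that all $a_j>0$ and that $\eps$ is small. Then $\beta$ is real and odd, and $E$ is real and even. Set $\Omega_\pm=\mu(\beta\pm\sqrt E)$. For $k\neq0$, the restriction of $\mu\cD(k)\bM(k)$ to the plane $\C\xi(k)\times\C$ equals $i\Omega_+\Pi_++i\Omega_-\Pi_-$, where the complementary projectors $\Pi_\pm(k)$ are bounded uniformly in $k$.
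\end{proposition}

\begin{proof}
In the original variables, the linearized equation is $\dot v_n=\JJ\sum_mH_m(\uphi_n)v_{n+m}$. The real $2\times2$ blocks of the Hessian satisfy $H_m(\varphi)^T=H_{-m}(\varphi+\kappa\cdot m)$. The sequence $v_n=e^{\lambda t+ik\cdot n}f(\uphi_n)$ is a solution exactly when $\cL_kf=\lambda f$, where
\[
\cL_kf=\JJ\Big(\omega\JJ f'+\sum_me^{ik\cdot m}H_m\,f(\cdot+\kappa\cdot m)\Big).
\]
The operator in parentheses is self-adjoint on $L^2(\TT;\C^2)$ with domain $H^1$. Hence $\cL_k^*=-\JJ^{-1}\cL_k\JJ$, and the spectrum of $\cL_k$ is invariant under $\lambda\mapsto-\bar\lambda$. At $\eps=0$ this spectrum is $i\omega\Z$, and each eigenvalue has algebraic multiplicity two. The perturbation is a bounded operator of norm $O(\eps)$, uniformly in $k$. So $\cL_k$ has exactly two eigenvalues in the disc $|\lambda|<|\omega|/2$, counted with multiplicity.

Let $k\neq0$ and $\lambda_\pm=i\mu(\beta\pm\sqrt E)$. Applying $\cT(t)^{-1}$ to the plane wave solutions of \eqref{e:linear} gives nonzero solutions of the above form, so $\lambda_\pm$ are eigenvalues of $\cL_k$. By \eqref{e:close} they lie in the disc and their imaginary parts have opposite signs. They are therefore the two eigenvalues in the disc, and the symmetry fixes each of them. Thus $\beta$ and $E$ are real. Their parity follows from $K(-k)=\overline{K(k)}$.

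In the orthonormal basis $(\xi/|\xi|,0)$, $(0,1)$ of the plane, the matrix of $\cD(k)\bM(k)$ is $\operatorname{diag}(|\xi|,1)\,K\operatorname{diag}(|\xi|,1)^{-1}$. Its entries are $O(|k|)$, and the gap $2\sqrt E$ between its eigenvalues is comparable to $|k|$. This bounds the projectors.
\end{proof}

In particular the linearized flow is bounded on $\cX$, although $K(0)$ is a Jordan block. The last step, which identifies the space-modulated norm with a conserved spectral norm by rescaling the phase mode, is the device used for cnoidal waves in \cite{Rod}.

We need two more facts about $\Omega_\pm$. They are proved in Appendix~\ref{s:oscillatory}.

\begin{lemma}\label{l:dispersion}
Assume that all $a_j>0$. There are an integer $s\geq4$ and $\vartheta>0$, depending only on $(a_j)$, with the following property. Let $\beta$ be real and odd, let $E$ be real and even with $E(0)=0$, and suppose that $\|\beta\|_{C^s}+\|E-E_0\|_{C^s}\leq\vartheta$. Let $\mu>0$ and $\Omega_\pm=\mu(\beta\pm\sqrt E)$. Then there are $C,c>0$ such that:
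\begin{enumerate}
\item For each $N\in\{1,\frac12,\frac14,\dots\}$ there is a cut-off $\phi_N:\TT^d\to[0,1]$, equal to one on $N/2<|k|\leq N$, with
\begin{equation}\label{e:decay}
\sup_n\Big|\int_{\TT^d}e^{i(t\Omega_\pm(k)+n\cdot k)}\phi_N(k)^2\,dk\Big|\leq\frac{CN^2}{|t|}.
\end{equation}
\item If $k_1+k_2+k_3=0$ in $\TT^d$, then for all signs $\sigma_1,\sigma_2,\sigma_3$,
\begin{equation}\label{e:nonresonance}
\Big|\sum_{i=1}^3\Omega_{\sigma_i}(k_i)\Big|\geq c\,\min_i|k_i|\,\max_i|k_i|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

For the discrete wave equation, sharper decay rates are known \cite{Sch,YZ}. We need a bound that allows anisotropy and survives a perturbation of the phase, so we prove \eqref{e:decay} directly.

\section{Stability estimates}\label{s:stability}

Except in Subsection~\ref{s:instability}, we now assume that all $a_j>0$. We take $s$ from Lemma~\ref{l:dispersion} and then fix $\eps$ so small that all the results of Section~\ref{s:preparation} apply. Constants implicit in $\lesssim$ may depend on $\eps$.

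\subsection{Function spaces}

We use the spaces of bounded quadratic variation of Koch and Tataru \cite{KoT}, and Bourgain's decomposition according to the distance to the dispersion relation \cite{Bou}. Let $P_N$ be the sharp Fourier projector on $N/2<|k|\leq N$. For a sign $\sigma$ and a right-continuous $u:\R\to\ell^2$, put $\tilde u(t)=e^{-it\Omega_\sigma(D)}u(t)$ and
\[
\|u\|_{\cV_\sigma}=\sup_t\|\tilde u(t)\|_2+\sup_{t_0<\dots<t_J}\Big(\sum_{j=1}^J\|\tilde u(t_j)-\tilde u(t_{j-1})\|_2^2\Big)^{1/2},\qquad
\|u\|_{\cZ_\sigma}^2=\sum_N\|P_Nu\|_{\cV_\sigma}^2 .
\]
We have $\|u\|_{\cV_\sigma}\lesssim\|u\|_{\cZ_\sigma}$, and bounded Fourier multipliers act boundedly on both spaces. Complex conjugation exchanges $\cV_+$ and $\cV_-$, because $-\Omega_+(-k)=\Omega_-(k)$.

Fix a Schwartz function $\varrho$ of integral one whose Fourier transform is supported in $[-1,1]$. For $\Lambda>0$, define $S_\Lambda u$ by convolving $\tilde u$ in time with $\varrho_\Lambda=\Lambda\varrho(\Lambda\,\cdot)$. We write $L^q\ell^p$ for $L^q(\R;\ell^p)$.

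\begin{lemma}\label{l:spaces}
If $2<q<\infty$ and $1/q+1/p=1/2$, then
\begin{equation}\label{e:Strichartz}
\|P_Nu\|_{L^q\ell^p}\lesssim N^{2/q}\|P_Nu\|_{\cV_\sigma}.
\end{equation}
The operators $S_\Lambda$ are uniformly bounded on $\cV_\sigma$, and
\begin{align}
\|(1-S_\Lambda)u\|_{L^2\ell^2}&\lesssim\Lambda^{-1/2}\|u\|_{\cV_\sigma},\label{e:half}\\
\|(1-S_\Lambda)u\|_{L^2\ell^2}&\lesssim\Lambda^{-1}\|(\partial_t-i\Omega_\sigma(D))u\|_{L^2\ell^2}.\label{e:one}
\end{align}
If $g\in L^1\ell^2$ is supported in $[0,\tau]$ and $u(t)=\int_0^te^{i(t-t')\Omega_\sigma(D)}g(t')\,dt'$, then
\begin{equation}\label{e:Duhamel}
\|u\|_{\cZ_\sigma}\lesssim\sup_v\Big|\int(g,v)_{\ell^2}\,dt\Big|\lesssim\|g\|_{L^1\ell^2},
\end{equation}
where $v$ ranges over the functions supported in $[0,\tau]$ with $\|v\|_{\cZ_\sigma}\leq1$.
\end{lemma}

\begin{proof}
By \eqref{e:decay} and interpolation, $e^{it\Omega_\sigma(D)}\phi_N(D)^2$ maps $\ell^{p'}$ to $\ell^p$ with norm $\lesssim(N^2/|t|)^{2/q}$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality give
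\[
\|e^{it\Omega_\sigma(D)}\phi_N(D)f\|_{L^q\ell^p}\lesssim N^{2/q}\|f\|_2 .
\]
We now use the embedding $V^2\subset U^q$, valid for $q>2$ \cite[Corollary~2.6]{HHK}. It concerns right-continuous Hilbert-valued functions that vanish at $-\infty$ and have quadratic variation at most one. Each such function equals $\sum_i\lambda_iu_i$, where $\sum|\lambda_i|\leq C_q$ and each $u_i$ is a step function whose successive values $f_j$ satisfy $\sum\|f_j\|^q\leq1$. Apply it to $P_N(\tilde u-\tilde u(-\infty))$. Using the free estimate on each step and on the constant $P_N\tilde u(-\infty)$ gives \eqref{e:Strichartz}.

Boundedness of $S_\Lambda$ follows from Minkowski's inequality. Splitting $\R$ into arithmetic progressions of step $|t'|$ gives $\|\tilde u-\tilde u(\cdot-t')\|_{L^2\ell^2}\leq|t'|^{1/2}\|u\|_{\cV_\sigma}$. The same quantity is also at most $|t'|\,\|\partial_t\tilde u\|_{L^2\ell^2}$. Integration against $|\varrho_\Lambda(t')|$ proves \eqref{e:half} and \eqref{e:one}.

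For \eqref{e:Duhamel}, note that $\tilde u$ vanishes for $t\leq0$ and is constant for $t\geq\tau$. It suffices to bound the variation of each $P_N\tilde u$ over a partition $(t_j)$ of $[0,\tau]$, which may depend on $N$. Let $f_j$ be the increments and $b_N=(\sum\|f_j\|_2^2)^{1/2}$. If $b_N\neq0$, define $v_N$ by $\tilde v_N=b_N^{-1}\sum_j\mathbf 1_{[t_{j-1},t_j)}f_j$. Then $\|v_N\|_{\cV_\sigma}\leq3$ and $\int(g,v_N)_{\ell^2}dt=b_N$. Testing with finite sums $\sum d_Nv_N$, where $\sum d_N^2\leq1$, proves the first inequality. The second is immediate.
\end{proof}

\subsection{The nonlinear estimate}

Consider a solution in $\cX$ on $[0,\tau]$, with $\|w\|_2$ so small that Proposition~\ref{p:reduction} applies. Put $z_\pm=\Pi_\pm(D)z$, $\Gamma_\pm(k)=\Pi_\pm(k)\cD(k)$ and $f=\bQ(z,z)+R$. Then $z=z_++z_-$, and
\begin{equation}\label{e:diagonal}
(\partial_t-i\Omega_\sigma(D))z_\sigma=\Gamma_\sigma(D)f,\qquad
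|\Gamma_\sigma(k)|\lesssim|k|,\qquad\|R\|_2\lesssim\|z\|_6^3,\qquad\|f\|_2\lesssim\|z\|_4^2 .
\end{equation}
Extend $f$ and $R$ by zero outside $[0,\tau]$, and extend $z_\pm$ to $\R$ by the equation in \eqref{e:diagonal}. Set
\[
\mathcal N=\mathcal N(\tau)=\|z_+\|_{\cZ_+}+\|z_-\|_{\cZ_-}.
\]
By \eqref{e:Duhamel}, this is a finite continuous function of $\tau$, with $\mathcal N(0)\lesssim\|z(0)\|_2$.

\begin{proposition}\label{p:apriori}
Uniformly in $\tau$, we have $\mathcal N\lesssim\|z(0)\|_2+\mathcal N^2+\mathcal N^3$.
\end{proposition}

\begin{proof}
Summing \eqref{e:Strichartz} over $N\leq1$ gives
\begin{equation}\label{e:spacetime}
\|z\|_{L^q\ell^p}\lesssim\mathcal N\qquad(2<q<\infty,\ 1/q+1/p=1/2).
\end{equation}
Hence $\|R\|_{L^1\ell^2}\lesssim\mathcal N^3$ and $\|f\|_{L^2\ell^2}\lesssim\mathcal N^2$. By \eqref{e:Duhamel}, the first of these bounds disposes of $R$.

The kernel of $\bQ$ is summable. So, by \eqref{e:Duhamel} again, it remains to prove
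\begin{equation}\label{e:trilinear}
\Big|\int_\R\sum_nu_1u_2u_3\,dt\Big|\lesssim\mathcal N^2+\mathcal N^3 .
\end{equation}
Here $u_1$ and $u_2$ are components of lattice translates of $z_{\sigma_1}$ and $z_{\sigma_2}$. The function $u_3$ is a component of $\overline{\Gamma_\sigma(D)^*v}$, with $v$ as in \eqref{e:Duhamel}, and $\sigma_3=-\sigma$. There are sequences with $\sum c_N^2\lesssim\mathcal N^2$ and $\sum d_N^2\lesssim1$ such that
\[
\|P_Nu_1\|_{\cV_{\sigma_1}}+\|P_Nu_2\|_{\cV_{\sigma_2}}\leq c_N,\qquad\|P_Nu_3\|_{\cV_{\sigma_3}}\leq Nd_N .
\]

Decompose each factor into pieces $v_i=P_{N_i}u_i$. The form in \eqref{e:trilinear} is continuous on $L^\infty([0,\tau];\ell^2)$, so it suffices to bound finite sums of these pieces. Let $i$ be the first index for which $N_i$ is minimal, and let $j,l$ be the other two. Put $L=N_i$ and $N=\max(N_j,N_l)$. The three frequencies add up to zero, so only the case $N_j,N_l\geq N/2$ contributes. Take $\Lambda=c'LN^2$ with $c'>0$ small, write $S=S_\Lambda$, and split
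\begin{equation}\label{e:split}
v_iv_jv_l=(1-S)v_i\cdot v_jv_l+Sv_i\cdot(1-S)v_j\cdot v_l+Sv_i\,Sv_j\,(1-S)v_l+Sv_i\,Sv_j\,Sv_l .
\end{equation}

The last term has zero integral. To see this, write it in Fourier variables and expand the three time convolutions. Fubini's theorem applies because $u_3$ has compact support in time. The integral in $t$ is
\[
\int e^{it\Phi}\varrho_\Lambda(t-t_1)\varrho_\Lambda(t-t_2)\varrho_\Lambda(t-t_3)\,dt,\qquad\Phi=\Omega_{\sigma_1}(k_1)+\Omega_{\sigma_2}(k_2)+\Omega_{\sigma_3}(k_3).
\]
It vanishes because $|\Phi|>3\Lambda$ by \eqref{e:nonresonance}.

In the second and third terms, estimate the factor carrying $1-S$ by \eqref{e:half}, place $Sv_i$ in $L^3\ell^6$, and place the remaining factor in $L^6\ell^3$. Including the weight $N_3\leq N$ carried by $u_3$, we obtain the bound
\[
N\,(LN^2)^{-1/2}L^{2/3}N^{1/3}\mathcal N^2=L^{1/6}N^{1/3}\mathcal N^2 .
\]
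This is summable over $L\leq N\leq1$.

In the first term, place $v_j$ and $v_l$ in $L^4\ell^4$. If $i=3$, the weight is $L$, and \eqref{e:half} gives $L(LN^2)^{-1/2}N\mathcal N^2=L^{1/2}\mathcal N^2$. This too is summable.

If $i\in\{1,2\}$, estimate \eqref{e:half} is too weak, and we use the conservation form of the equation for $u_i$ instead. Fix $N_j$ and $N_l$, and sum over the corresponding values of $L$. Orthogonality, \eqref{e:one} and \eqref{e:diagonal} give
\[
\Big\|\sum_L(1-S_{c'LN^2})P_Lu_i\Big\|_{L^2\ell^2}^2\lesssim\sum_L\frac{L^2}{(LN^2)^2}\|P_Lf\|_{L^2\ell^2}^2\lesssim N^{-4}\mathcal N^4 .
\]
Name the other indices so that $l=3$. Then $\|v_j\|_{L^4\ell^4}\|v_3\|_{L^4\ell^4}\lesssim N^2c_{N_j}d_{N_3}$, so the contribution is $\lesssim\mathcal N^2c_{N_j}d_{N_3}$. Since $N_j$ and $N_3$ differ by a factor at most two, the Cauchy--Schwarz inequality bounds the sum by a multiple of $\mathcal N^3$. This proves \eqref{e:trilinear}.
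\end{proof}

\subsection{Bounded stability}

\begin{proof}[Proof of Theorem~\ref{t:bounded}]
Choose $c_0>0$ such that, on the ball $\|w\|_2\leq c_0$, Proposition~\ref{p:reduction} applies and the vector field \eqref{e:psi-r} is bounded and Lipschitz. Let $\delta$ be small. As long as the solution stays in this ball, Proposition~\ref{p:apriori} and the continuity of $\mathcal N$ give $\mathcal N(\tau)\lesssim\|z(0)\|_2$. By \eqref{e:equivalence}, $\|w(\tau)\|_2\lesssim\|w(0)\|_2$, and this bound is less than $c_0/2$ when $\delta$ is small enough. So the solution never leaves the ball, exists for all $t\geq0$, and satisfies
\begin{equation}\label{e:global}
\sup_{\tau\geq0}\big(\mathcal N(\tau)+\|w(\tau)\|_2\big)\lesssim\|w(0)\|_2 .
\end{equation}
Reversing time amounts to changing $H$ into $-H$, which leaves the profile and the indices unchanged. This covers negative times.
\end{proof}

\subsection{Instability}\label{s:instability}

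\begin{proof}[Proof of Theorem~\ref{t:unstable}]
Proposition~\ref{p:reduction} and \eqref{e:close} hold whatever the signs of the indices. At $k=\pi\ee_j$ we have $E=4a_j+O(\mu)$ and $\beta=O(\mu)$. So $K(k)$ has an eigenvalue with real part $2\sqrt{|a_j|}+O(\mu)>0$. Wave packets whose frequencies concentrate at this point show that $\exp(2\pi\mu K(D)/|\omega|)$ has spectral radius larger than one on $\cX$.

This operator is conjugate, through $\cT(0)$, to the derivative at $0$ of the period map of \eqref{e:psi-r}. We conclude with \cite[Theorem~5.1.5]{Hen}: a fixed point of a $C^2$ map on a Banach space is Lyapunov unstable if the derivative there has spectral radius larger than one.
\end{proof}

\section{Asymptotic behavior}\label{s:behavior}

By time reversal, it suffices to consider $t\geq0$.

\subsection{Decay}

\begin{proof}[Proof of Theorem~\ref{t:asymptotic}]
The space-time bounds follow from \eqref{e:equivalence}, \eqref{e:spacetime} and \eqref{e:global}. The function $t\mapsto\|w(t)\|_4$ lies in $L^4$, and it is Lipschitz because $\|\dot w\|_2\lesssim\|w\|_2$. Hence it tends to zero, and so does $\|w(t)\|_\infty$.

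If $|\psi_n(t)|\geq\lambda>0$, then $|\psi(t)|\geq\lambda/2$ on the ball of radius $\lambda/(2\|w(t)\|_\infty)$ around $n$. This radius tends to infinity, while $\psi(t)$ stays bounded in $\ell^{2d/(d-2)}$. Therefore $\|\psi(t)\|_\infty\to0$, and \eqref{e:coordinates} gives the result.
\end{proof}

\subsection{Scattering}

\begin{proof}[Proof of Theorem~\ref{t:scattering}]
By \eqref{e:global}, the functions $\tilde z_\pm$ have finite quadratic variation on $[0,\infty)$, so they converge in $\ell^2$. Their sum is $e^{-t\mu\cD\bM}z(t)$, which lies in the closed subspace $\{(\nabla\chi,\zeta):(\chi,\zeta)\in\cX\}$. By Proposition~\ref{p:spectrum}, the group $e^{t\mu\cD\bM}$ is bounded on this subspace. Hence \eqref{e:linear} has a solution in $\cX$ for which $z^\infty=(\nabla\chi^\infty,\zeta^\infty)$ satisfies $\|z(t)-z^\infty(t)\|_2\to0$.

Put $(\psi^+,r^+)=\cT(t)^{-1}(\chi^\infty,\zeta^\infty)$ and $w^+=(\nabla\psi^+,r^+)$, so that $z^\infty=T[\uphi]w^+$. The operator $T[\varphi]-T[\uphi]$ has norm $\lesssim\|\psi\|_\infty$ on $\ell^2$, and $T[\uphi]$ is uniformly invertible. Since $z=T[\varphi]w+\cO_2$,
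\[
\|w-w^+\|_2\lesssim\|z-z^\infty\|_2+(\|\psi\|_\infty+\|w\|_\infty)\|w\|_2\longrightarrow0 .\qedhere
\]
\end{proof}

\appendix

\section{Stability indices of the examples}\label{s:examples}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
(1) Introduce angle--action variables near the orbit, with $q(\theta,I_*)=q_*(\theta)$. This change of variables preserves smallness of perturbations in $\ell^2$. We have $h''(I_*)=\omega\,\omega_E$ with $\omega>0$, and $W_j=\frac12(q(\theta',I')-q(\theta,I))^2$. An integration by parts gives
\[
\overline W_j''(y)=\frac1{2\pi}\int_0^{2\pi}q_*'(\theta)\,q_*'(\theta+y)\,d\theta .
\]

(2) Substituting $\lambda q_n(\lambda t)$ for $q_n(t)$ gives $\ddot q_n+q_n^3=\eps(\Delta q_n-mq_n)$ with $\eps=\lambda^{-2}$. We include $mq^2/(2d)$ in each $W_j$, which only adds a constant to $\overline W_j$. The frequency of $\ddot q+q^3=0$ is proportional to the fourth root of the energy, so $\omega_E>0$. The solution of amplitude one is the Jacobi function $\operatorname{cn}$ of modulus $1/\sqrt2$. By its classical Fourier series, $q_*(\theta)$ is proportional to $\sum\cos(l\theta)/\cosh(l\pi/2)$, summed over odd $l\geq1$. Thus $a_j$ is a positive multiple of
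\[
\sum_{l\geq1\text{ odd}}\frac{l^2\cos(l\kappa_j)}{\cosh^2(l\pi/2)} .
\]
For odd $l$ we have $|\cos(l\kappa_j)|\leq l|\cos\kappa_j|$. Moreover $4\sum_{l\geq3\text{ odd}}l^3e^{-l\pi}<0.01$, while $\cosh^{-2}(\pi/2)>0.15$. The first term dominates, so $a_j$ has the sign of $\cos\kappa_j$.

(3) With $q_n(t)=\theta_n(vt)$ we obtain \eqref{e:lattice} for $\eps=v^{-2}$, $h=I^2/2$ and $W_j=\frac12(\theta'-\theta)^2+V(\theta)/d$. For $I_*=1$ we find $\omega=1$ and $a_j=1$.
\end{proof}

\section{Proofs of the dispersion and non-resonance estimates}\label{s:oscillatory}

We prove Lemma~\ref{l:dispersion}, and we may take $\mu=1$. Since $E-E_0$ vanishes to second order at $0$, for small $\vartheta$ the function $E$ is comparable to $|k|^2$ and $\sqrt E$ is Lipschitz. Constants below are uniform for small $\vartheta$.

\begin{proof}[Proof of \eqref{e:decay}]
Call a smooth phase $\Psi_0$ \emph{robust} at $k_*$ if, for some $s$,
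\[
\Big|\int e^{i(t\Psi(k)+x\cdot k)}g(k)\,dk\Big|\lesssim|t|^{-1}\|g\|_{C^s}
\]
holds uniformly for all $x$, all $g$ supported in a small neighborhood of $k_*$, and all real $\Psi$ close to $\Psi_0$ in $C^s$ on a fixed larger neighborhood.

We make two reductions. First, we may subtract the affine part of $\Psi_0$ and take $x=0$. Indeed, small values of $x/t$ can be absorbed in $\Psi$. For the others, one integration by parts suffices once the neighborhoods of $k_*$ and $\Psi_0$ have been shrunk. Second, by Fubini's theorem it is enough that the restriction of $\Psi_0$ to some affine subspace through $k_*$ be robust, since restrictions to nearby parallel subspaces are small perturbations of it. The stationary phase formula holds uniformly for phases close to one with a nondegenerate critical point \cite[Theorem~7.7.5]{Hor}. Applied in a suitable plane, it shows that a phase is robust wherever its Hessian has rank at least two.

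\emph{Low frequencies.} On a fixed annulus,
\[
N^{-1}\Omega_\pm(Nk)=\pm\Big(\sum_ja_jk_j^2\Big)^{1/2}+O(\vartheta+N^2)\quad\text{in }C^s .
\]
The Hessian of the main term has rank $d-1\geq2$. Take $\phi_N=\phi(\cdot/N)$ for a fixed smooth annular cut-off $\phi$. By compactness and scaling, there is $N_0>0$ such that the integral in \eqref{e:decay} is $\lesssim N^d(N|t|)^{-1}\leq N^2/|t|$ for $N\leq N_0$ and $\vartheta$ small.

\emph{Other frequencies.} Only finitely many $N$ remain, and we take for $\phi_N$ a smooth function vanishing near $0$. It suffices to show that $\sqrt{E_0}$ is robust at every $k_*\neq0$. Its Hessian is a positive multiple of
\[
\operatorname{diag}(a_j\cos k_j)-E_0^{-1}\,vv^T,\qquad v=(a_j\sin k_j)_j .
\]
If no cosine vanishes, the rank is at least $d-1$. If $\cos k_i=0$ and $\cos k_j\neq0$, the principal minor with indices $i,j$ equals $-E_0^{-1}a_i^2a_j\cos k_j\neq0$. Up to reflections, this leaves only $k_*=(\frac\pi2,\dots,\frac\pi2)$.

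At that point, restrict the phase to $k=k_*+(y,0)$ with $y\in\R^3$. Then $E_0=E_0(k_*)+2\sum_{j\leq3}a_j\sin y_j$. Put $u=\sum a_jy_j$ and $P(y)=\sum a_jy_j^3$. Modulo an affine function,
\[
\sqrt{E_0}=-c_1u^2+c_2u^3-c_3P(y)+O(|y|^4),\qquad c_1,c_3>0 .
\]
Use linear coordinates $(u,y')$, with $y'$ in the plane $u=0$. For any nearby phase and $|t|\geq1$, stationary phase in $u$ reduces the integral to
\[
|t|^{-1/2}\int e^{it\Phi(y')}g_1(y')\,dy'+O(|t|^{-1}).
\]
Here $g_1$ is bounded in $C^1$ and supported in a small closed disc. The critical value $\Phi$ is close in $C^3$ to a fixed function $-c_3P(y')+O(|y'|^4)$, because the unperturbed critical point satisfies $u=O(|y'|^2)$. We must bound the remaining integral by a multiple of $|t|^{-1/2}$.

The linear map that sends $y'$ to the Hessian of $P|_{u=0}$ at $y'$ is injective. Indeed, suppose that $\sum a_jy_j\nu_j^2=0$ for all $\nu$ in the plane. Taking $\nu=a_j\ee_i-a_i\ee_j$ gives $y_i/a_i+y_j/a_j=0$ for all three pairs $i\neq j$, so $y=0$. It follows that, on a small enough disc, $|\Phi''(y')-\Phi''(y'')|\geq c|y'-y''|$. If $y_*$ minimizes $|\Phi''|$ on the disc, then
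\[
|\Phi''(y')|\geq\tfrac c2\,|y'-y_*| .
\]
Split the disc into the regions $\rho\leq|y'-y_*|\leq2\rho$, with $\rho$ dyadic. Cover each region by a bounded number of discs whose radius is a small multiple of $\rho$, and take a partition of unity adapted to this covering. Since $\Phi''$ is Lipschitz, each piece has a unit vector $\nu$ with $|\partial_\nu^2\Phi|\gtrsim\rho$ throughout.

Van der Corput's lemma \cite[Chapter~VIII]{Ste} states that $|\int e^{i\Phi}g|\leq C\lambda^{-1/2}(\sup|g|+\int|g'|)$ on any interval where $|\Phi''|\geq\lambda$. Apply it on the lines parallel to $\nu$ and integrate over a transverse width $O(\rho)$. Each piece contributes $\lesssim\rho\,(|t|\rho)^{-1/2}$, and the sum over $\rho$ is $\lesssim|t|^{-1/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{e:nonresonance}]
We may assume that $0<|k_1|\leq|k_2|\leq|k_3|$, so that $|k_3|\leq2|k_2|$. For a periodic function $f$ with $f(0)=0$,
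\begin{equation}\label{e:second}
f(k_1+k_2)-f(k_1)-f(k_2)=\int_0^1\!\!\int_0^1f''(t_1k_1+t_2k_2)(k_1,k_2)\,dt_1\,dt_2 .
\end{equation}
Since $\beta$ is odd, this gives $|\sum\beta(k_i)|\lesssim\vartheta|k_1||k_2|^2$. It therefore suffices to prove $|\sum\sigma_i\rho_i|\gtrsim|k_1||k_2|^2$, where $\rho_i=\sqrt{E(k_i)}$. Consider the quadratic form
\[
\mathcal H(f)=4f(k_1)f(k_2)-\big(f(k_1+k_2)-f(k_1)-f(k_2)\big)^2 .
\]
It factors as in Heron's formula:
\[
\mathcal H(E)=(\rho_1+\rho_2+\rho_3)(-\rho_1+\rho_2+\rho_3)(\rho_1-\rho_2+\rho_3)(\rho_1+\rho_2-\rho_3).
\]
The first two factors are $O(|k_2|)$. The last two are $O(|k_1|)$, because $\sqrt E$ is Lipschitz. So every factor has modulus $\gtrsim|k_1||k_2|^2$ once we know that
\begin{equation}\label{e:Heron}
\mathcal H(E)\gtrsim|k_1|^2|k_2|^4 .
\end{equation}

First take $E=E_0$. The map $k\mapsto(\sqrt{a_j}\,e^{ik\cdot\ee_j})_j$ sends $0$, $k_1$ and $k_1+k_2$ to three distinct points of a sphere in $\C^d$ with squared radius $\sum a_j$. They form a triangle with sides $\rho_1,\rho_2,\rho_3$, whose circumradius $R_c$ is at most the radius of the sphere. Hence
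\[
\mathcal H(E_0)=16\,(\text{area})^2=\frac{(\rho_1\rho_2\rho_3)^2}{R_c^2}\gtrsim|k_1|^2|k_2|^4 .
\]

To perturb this bound, let $f,g$ be even, vanish at $0$, and have $C^4$ norm $O(1)$. Let $q_f,q_g$ be their quadratic Taylor polynomials, also viewed as symmetric bilinear forms. Then $f(k_i)=q_f(k_i)+O(|k_i|^4)$, and \eqref{e:second} equals $2q_f(k_1,k_2)+O(|k_1||k_2|^3)$. The polarization of $\mathcal H$ is thus
\[
\mathcal H(f,g)=2\big[q_f(k_1)q_g(k_2)+q_g(k_1)q_f(k_2)-2q_f(k_1,k_2)q_g(k_1,k_2)\big]+O(|k_1|^2|k_2|^4).
\]
The bracket is unchanged when a multiple of $k_2$ is added to $k_1$, so it is $O(|k_1\wedge k_2|^2)$. For $f=g=E_0$ it is twice a Gram determinant, and so is comparable to $|k_1\wedge k_2|^2$. Consequently
\[
|k_1\wedge k_2|^2\lesssim\mathcal H(E_0)+|k_1|^2|k_2|^4\lesssim\mathcal H(E_0),
\]
and therefore $|\mathcal H(f,g)|\lesssim\mathcal H(E_0)$ for all such $f,g$. Expanding around $E_0$ gives $\mathcal H(E)=(1+O(\vartheta))\mathcal H(E_0)$, which proves \eqref{e:Heron}.
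\end{proof}

\end{document}
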